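\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\newtheorem{remark}[thm]{Remark}
\newtheorem{exmpl}[thm]{Example}

\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hh}{H}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cone}{cone}
\newcommand{\HOM}{\mathcal{H}\mathit{om}}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbf D}
\newcommand{\tw}[1]{\langle #1\rangle}
\let\mc\mathcal
\let\mf\mathfrak

\begin{document}
\title[Locally free generators and finite covers]{On locally free generators for schemes with a finite quasiprojective cover}
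\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that vector bundles generate the quasicoherent sheaves on a quasicompact quasiseparated scheme as soon as it has a finite, or merely integral, surjective cover by a scheme with an ample invertible sheaf. The cover need not be flat. This gives a positive answer to Totaro's question on the resolution property, in every dimension and characteristic, for Noetherian schemes with quasiprojective normalization and for schemes of finite type over a field in which every finite set of points has an affine neighbourhood.
\end{abstract}

\maketitle

\section{Introduction}

Consider a quasicompact quasiseparated scheme $X$ and its category $\QCoh(X)$ of quasicoherent sheaves. The existence of flat generators in this category is completely understood: they exist if $X$ is semiseparated \cite{M}, and Sl\'avik and \v S\v tov\'\i\v cek proved that they exist in no other case \cite{SS}. For $K$-theory and for the construction of quotient presentations, however, one needs generators which are both flat and finitely presented, that is, vector bundles. If these exist, $X$ is said to have the \emph{resolution property}. Totaro's question \cite[Question 1]{Tot} asks in particular whether all separated Noetherian schemes have it; see \cite{AHL} for a recent discussion.

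The classical sufficient condition is an ample family of invertible sheaves \cite{Bo,Il}. Beyond it, the general results are confined to low dimension. Schr\"oer and Vezzosi treated normal separated surfaces \cite{SV}, and Gross removed the normality assumption \cite{Gr1}. Mathur and Schr\"oer showed that a reduced separated excellent scheme has the resolution property outside a closed set of codimension at least three \cite{MS}. It is also known that the property descends along finite locally free covers \cite{Gr2}, because direct images of vector bundles are then vector bundles.

The last argument says nothing about a normalization, the inclusion of the reduced subscheme, or the cover by the irreducible components. These maps are hardly ever flat, and already the simplest gluings of projective varieties destroy all ample families (Example~\ref{ex-veronese}). We show that flatness is unnecessary when the covering scheme is quasiprojective.

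\begin{mainthm}[see Theorem~\ref{main} and Corollary~\ref{classes}]
Let $X$ be a quasicompact quasiseparated scheme which admits an integral surjective morphism from a scheme with an ample invertible sheaf. Then $\QCoh(X)$ is generated by vector bundles. In particular, the following schemes have the resolution property:
\begin{enumerate}
\item Noetherian schemes whose normalization has an ample invertible sheaf;
\item schemes of finite type over a field in which every finite set of points lies in an open affine set.
\end{enumerate}
\end{mainthm}

No relation between the ample sheaf and $X$ is required, not even a numerical one.

The proof starts with perfect complexes which generate $\QCoh(X)$ and shortens them one step at a time. In the cone of a suitable map between two such complexes, one of them dualized, both ends cancel. The two cancellations impose opposite inequalities on the sizes of the complexes. To satisfy both, we construct a complex which has only two terms outside a closed set that can be moved. A sum of $h$ copies in general position generates $h$ times as much as a single copy, whereas the cost of removing its remaining terms is independent of $h$.

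Several ideas come from earlier work. Moving a bad locus into general position, cancelling it by a generic map, and then eliminating the parameters by a theorem of Skolem type is the strategy of de Jong's proof of Gabber's theorem on Brauer groups \cite{dJ}; there an ample sheaf on $X$ itself is available. Coherent substitutes for anti-ample sheaves are used in \cite{Gr1}, and induction along the conductor is familiar from \cite{Fe,Ko}. We also rely on the approximation of sheaves by perfect complexes, due to Lipman and Neeman \cite{LN}.

Section~\ref{sec-enlarge} constructs the complex which generically has two terms. Section~\ref{sec-bounds} provides uniform estimates for families of complexes, and Section~\ref{sec-amplitude} carries out the shortening. These three sections deal with proper schemes over one convenient base ring. The general case is deduced in Section~\ref{sec-generators}.

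\begin{notation}
Complexes on a Noetherian scheme are bounded above, have coherent cohomology sheaves $\mc H^q$, and are viewed in the derived category. Their tensor products, inverse images and direct images are derived. We write $M\in\DD^{\le q}$ if $\mc H^i(M)=0$ for $i>q$, and call a map \emph{onto in degree $q$} if it is surjective on $\mc H^q$. A perfect complex $E$ has \emph{amplitude} $[a,b]$ if $E\in\DD^{\le b}$ and $E^\vee\in\DD^{\le -a}$. Vector bundles are the perfect complexes of amplitude $[0,0]$.

A complex $M$ is \emph{built from} $M_1,\dots,M_g$ if there are maps $0=F_0\to\dots\to F_g=M$ whose cones are the $M_i$ in some order. This relation is transitive by the octahedral axiom. We often use the following instance of it, which expresses the exactness of the Koszul complex.
\begin{itemize}
\item[(K)] Let $\tau_1,\dots,\tau_r$ generate an invertible sheaf $\mc A$ and let $k\ge0$. The cone of $(\tau_1^k,\dots,\tau_r^k)\colon(M\otimes\mc A^{-k})^r\to M$ is built from $\binom ri$ copies of $M\otimes\mc A^{-ik}[i-1]$, where $2\le i\le r$.
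\end{itemize}
\end{notation}

\section{Existence of flat enlargements}\label{sec-enlarge}

Let $A$ be the localization of $\ZZ[t_1,t_2,\dots]$ at the set of all primitive polynomials, and let $A_n$ be the analogous ring in $t_1,\dots,t_n$. Every element of $A$ is a unit times an integer. Thus $A$ is a principal ideal domain of characteristic zero, and so it is excellent. Until the end of Section~\ref{sec-amplitude}, all schemes are of finite type over $A$, products and projective spaces are taken over $A$, and \emph{relative dimension} means the largest dimension of a fibre over $\Spec A$.

Any finite collection of schemes, coherent sheaves and maps is defined over some $A_n$. If $Z=Z_n\otimes_{A_n}A$, the fibres of $Z\to Z_n$ are irreducible, and we call their generic points \emph{$n$-constant}. Equivalently, $z$ is $n$-constant if $t_{n+1},t_{n+2},\dots\in\kappa(z)$ are algebraically independent over the residue field of the image of $z$ in $Z_n$. Such a point is $n'$-constant for all $n'\ge n$. A subset of $Z$ is \emph{constant} if all its points are $n$-constant for one $n$. Images of constant sets, and their preimages under finite maps, are constant. For a closed subscheme defined over $A_n$, the generic points of its fibres over $\Spec A$ are $n$-constant. In particular, adding a closed point to a constant set gives a constant set.

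Let global sections $v_1,\dots,v_m$ generate a coherent sheaf. By a \emph{generic section} we mean $\sum_it_{n+i}v_i$, where $n$ is large enough for all the data and constant sets chosen previously. Several generic sections are formed with disjoint sets of variables. On a proper scheme we let the $v_i$ generate the module of all global sections.

\begin{lemma}\label{generic}
Let $\mc F$ be a globally generated coherent sheaf on a scheme of relative dimension at most $e$.
\begin{enumerate}
\item If the stalks of $\mc F$ on a constant set can be generated by $r$ elements, then $r$ generic sections generate these stalks.
\item If all stalks can be generated by $r$ elements, then $r+e$ generic sections generate $\mc F$.
\item If $\mc F$ is locally free of rank greater than $e$, a generic section vanishes nowhere.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), a suitable minor is a non-zero polynomial in algebraically independent elements. For (2) and (3), work over a residue field $k$ of $A_n$. At each point, the coefficients for which the conclusion fails form a set of codimension greater than $e$. The coefficients for which it fails somewhere are therefore not dense in the affine space over $k$, and the new variables give the generic point of this space.
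\end{proof}

From now on, $X$ is a proper scheme of relative dimension at most $d$ which has a finite surjective cover by a projective scheme. Closed subschemes of $X$ satisfy the same hypothesis. The normalization of $X_{\mathrm{red}}$ is projective, as one sees by taking norms \cite[II, 6.6.2]{EGA}. For $N>2d$, call a closed subscheme of $X\times\PP^N$ \emph{admissible} if it is finite over both factors.

\begin{prop}\label{enlarge}
Let $\Gamma\subseteq X\times\PP^N$ be admissible, $S\subseteq\Gamma$ a constant set and $\Xi\subseteq\PP^N$ a closed set of relative dimension at most $d$. There is an admissible subscheme $D\supseteq\Gamma$ such that $D\setminus\Gamma$ does not meet $X\times\Xi$ and the ideal of $D$ is generated by $N$ elements at each point of $S$. In particular, $D$ is flat over $X$ at these points.
\end{prop}
\begin{proof}
If $N$ local equations cut out a finite set in a fibre of $X\times\PP^N\to X$, they form a regular sequence there, so they define a subscheme flat over $X$. This gives the last assertion. For the rest we use Noetherian induction on $X$. Put $P=X\times\PP^N$ and let $\mc I$ be the ideal of $\Gamma$.

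Suppose first that the nilradical $\mf n$ of $\OO_X$ is non-zero, and let $\mf n^e=0$. Induction gives a subscheme $D_0\subseteq X_{\mathrm{red}}\times\PP^N$ containing the restriction of $\Gamma$. Let $\mc I_0\subseteq\OO_P$ be its ideal and put $\mc J=\mc I\cap\mc I_0$. Since $\mc I_0\subseteq\mc I+\mf n\OO_P$, we have $\mc I_0=\mc J+\mf n\OO_P$. The sheaf $\OO(1)$ is ample on $V(\mc J^{e+1})$. Let $D\subseteq V(\mc J^{e+1})$ be cut out by $N$ generic sections of $(\mc J/\mc J^{e+1})(m)$, with $m$ large. Then $D$ contains $\Gamma$ and has the same points as $D_0$. At $p\in S$, lift the sections to $g_1,\dots,g_N\in\mc J_p$. Lemma~\ref{generic}(1) and Nakayama's lemma give $\mc I_{0,p}=(g)+\mf n\OO_{P,p}$. Hence $\mc J_p^e\subseteq(g)$, and the ideal of $D$ at $p$ is $(g)$.

Now let $X$ be reduced and non-empty, with normalization $X'$ and conductor $\mf c$. Put $P'=X'\times\PP^N$ and view $\OO_P$ as a subring of $\OO_{P'}$. By the Artin--Rees lemma, some positive power $\mf a$ of $\mf c$ satisfies
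\begin{equation}\label{artin-rees}
\mf a\OO_{P'}\cap\mc I\OO_{P'}\subseteq\mf c\,\mc I\OO_{P'}\subseteq\mc I.
\end{equation}
Apply the induction hypothesis to $X_1=V(\mf a)$ and the restriction of $\Gamma$. We obtain $D_1\subseteq X_1\times\PP^N$ with ideal $\mc I_1\subseteq\OO_P$. As before, $\mc J=\mc I\cap\mc I_1$ satisfies $\mc I_1=\mc J+\mf a\OO_P$. The subscheme $B=V(\mc J\OO_{P'})$ is finite over $X'$ and over $\PP^N$.

Choose a very ample sheaf $\mc A$ on $P'$. Let $m$ be so large that the sections of $\mc J\OO_{P'}\otimes\mc A^m$ generate this sheaf and separate any $d+2$ points outside $B$ in any geometric fibre of $P'$ over $\Spec A$. Let $D'\subseteq P'$ be cut out by $N$ generic sections, and let $D$ be the schematic image of $D'\sqcup\Gamma$ in $P$.

To check admissibility, let $\mu$ bound the number of points in the geometric fibres of $B\to X'$, and let $\Lambda$ be a union of $N(\mu+d+1)$ generic hyperplanes in $\PP^N$. Consider the schemes parametrizing the following $j$-tuples of distinct points of $P'\setminus B$:
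\begin{itemize}
\item single points of $X'\times\Xi$;
\item pairs with the same image in $\PP^N$;
\item $(d+1)$-tuples in $X'\times\Lambda$ with the same image in $X'$.
\end{itemize}
Their relative dimensions are at most $2d$, $2d+N$ and $d+(d+1)(N-1)$, which is less than $jN$ in each case. By Lemma~\ref{generic}(3), no such tuple lies in $D'$. The first case gives the assertion about $\Xi$, and the second shows that $D'$ is finite over $\PP^N$. A curve in a geometric fibre of $D'\to X'$ would meet each hyperplane of $\Lambda$. As at most $N$ of these pass through one point, the curve would contain $d+1$ points of $\Lambda$ outside $B$, contrary to the third case. Thus $D$ is admissible.

Finally, let $p\in S$, let $R=\OO_{P,p}$ and let $R'$ be the corresponding semilocal ring of $P'$. Write $g_1,\dots,g_N\in\mc JR'$ for the equations of $D'$. We claim that they can be chosen in $\mc I_p$. If $p$ does not lie over $X_1$, this is clear since $R=R'$. Otherwise, choose $a_1,\dots,a_N\in\mc J_p$ generating $\mc I_{1,p}/\mf aR$. Both the $a_i$ and, by Lemma~\ref{generic}(1), the $g_i$ generate $(\mc JR'+\mf aR')/\mf aR'$. Over a semilocal ring, two generating $N$-tuples of a module differ by an invertible matrix. We may therefore assume $g_i-a_i\in\mf aR'$, and then $g_i\in\mc I_p$ by~\eqref{artin-rees}.

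By the first paragraph, $R/(g)$ is flat over $X$, so it embeds into its base change $R'/(g)R'$. Hence $R\cap(g)R'=(g)\subseteq\mc I_p$, and this is the ideal of $D$ at $p$.
\end{proof}

\begin{cor}\label{split-cover}
There is a finite morphism $f\colon Y\to X$ such that $Y$ is projective and $\OO_X\to f_*\OO_Y$ is locally a split monomorphism.
\end{cor}
\begin{proof}
For a closed point $x\in X$, apply Proposition~\ref{enlarge} with $\Gamma=S$ a closed point over $x$. This gives a projective scheme $D_x$, finite over $X$ and flat at a point over $x$. After completion at $x$, its algebra has a non-zero free direct factor, so it admits a linear form sending $1$ to $1$. By faithful flatness, such a form exists near $x$. Take for $Y$ the disjoint union of finitely many $D_x$.
\end{proof}

Fix such an $f$ and a closed embedding $Y\subseteq\PP^N$ with $N>2d$. Let $\Gamma\subseteq X\times\PP^N$ be the graph of $f$ and $\pi\colon X\times\PP^N\to X$ the projection. By a \emph{kernel} we mean a bounded complex $\mc K$ on $X\times\PP^N$ whose support is finite over $X$, and we put
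\[ \mc K\tw m=\pi_*(\mc K(m)),\qquad \mc L_s=\OO_\Gamma\tw{-s}=f_*\OO_Y(-s). \]
The operation $\mc K\mapsto\mc K\tw m$ commutes with taking cohomology sheaves. If $\mc K$ is perfect, then so is $\mc K\tw m$, and Grothendieck duality gives
\begin{equation}\label{duality}
\mc K\tw m^\vee\cong\bigl(\mc K^\vee(-N-1)[N]\bigr)\tw{-m}.
\end{equation}

\begin{prop}\label{two-term}
For each constant set $\Sigma\subseteq X$ there is a perfect kernel $\mc G\in\DD^{\le0}$ with admissible support, together with a map $\mc G\to\OO_\Gamma$ onto in degree $0$, such that every $\mc G\tw m$ has amplitude $[-1,0]$ at all points of $\Sigma$.
\end{prop}
\begin{proof}
By taking a finite direct sum, it is enough to make the map surjective over one given closed point $x$. We may assume $x\in\Sigma$. Apply Proposition~\ref{enlarge} with $S=\Gamma\cap\pi^{-1}(\Sigma)$ and $\Xi=Y$, obtaining $D\supseteq\Gamma$. The images in $\PP^N$ of $S$ and of the non-flat locus of $D\to X$ are disjoint, since $\Gamma$ embeds into $\PP^N$ and $D\setminus\Gamma$ maps to the complement of $Y$. By Lemma~\ref{generic}(1), there is a form $w$ of positive degree which vanishes on the non-flat locus and at no point of $S$. On the open set $\Omega=\{w\ne0\}\subseteq X\times\PP^N$, the sheaf $\OO_D$ is flat over $X$, hence perfect.

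For every $r>0$ there is a perfect complex $Q$ supported on $D$ and a map $Q\to\OO_D$ with cone in $\DD^{\le-r}$; see \cite{LN} and, for the version with supports, \cite[08ES]{Stacks}. If $r$ is large, $\OO_D|_\Omega$ has no non-zero map to the restriction of the cone. So $Q|_\Omega\cong\OO_D|_\Omega\oplus Q'$. Let $e$ be the projector onto the first summand. Since $Q$ is perfect, $w^je$ extends to a map $e'\colon Q\to Q(j\deg w)$ for all large $j$.

Put $k=(j+1)\deg w$, with $j$ so large that the forms of degree $k$ vanishing on $Y$ generate its ideal sheaf. Let $v$ be a generic such form, and define
\[ s=w^{j+1}+v,\qquad\mc G'=\cone\bigl(s-we'\colon Q\to Q(k)\bigr). \]
The form $s$ is non-zero at every point of $D$ over $\Sigma$. Indeed, it equals $w^{j+1}$ on $\Gamma$, and outside $\Gamma$ we use the algebraic independence of the coefficients of $v$.

Where $s\neq0$ and $w=0$, the map $s-we'$ is invertible on derived fibres, so $\mc G'$ vanishes. On $\Omega$, this map is $v$ on the first summand and $s$ on the second. Therefore
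\[ \mc G'\cong\bigl[\OO_D\xrightarrow{\ v\ }\OO_D(k)\bigr]\quad\text{on }\{ws\ne0\}, \]
a complex of $X$-flat sheaves in degrees $-1$ and $0$. This proves the assertion about amplitudes. Since $v$ vanishes on $\Gamma$, on the same open set we have a map $\mc G'\to\OO_\Gamma(k)$ onto in degree $0$. Multiplied by a power of $ws$, it extends to a map $\mc G'\to\OO_\Gamma(k')$, and we take $\mc G=\mc G'(-k')$.
\end{proof}

\section{Linear bounds for families of complexes}\label{sec-bounds}

The only property of the finite cover $f$ used in this section, apart from the embedding $Y\subseteq\PP^N$, is the local splitting. The results therefore apply also to each closed subscheme $Z\subseteq X$ and its cover $Y\times_XZ$.

A \emph{family} is a sequence $\mf M=(\mf M_u)_{u\ge1}$ of classes of complexes. A family on $X$ is \emph{bounded} if there are finitely many kernels and a constant $C$ such that each member of $\mf M_u$ is built from at most $C$ complexes $\mc K\tw m$, where $\mc K$ is one of these kernels and $|m|\le Cu$. It is \emph{perfectly bounded} if the kernels can be chosen perfect. Both notions are preserved by a fixed shift, by taking cones of arbitrary maps and by replacing $u$ with a fixed multiple. The second is also preserved by duals, by~\eqref{duality}. A fixed coherent sheaf forms a bounded family, as one sees by placing it on a constant section of $\pi$; for $\OO_X$ this family is perfectly bounded.

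Let $\mc C$ be the coherent sheaf on $Y$ with $f_*\mc C=\HOM(f_*\OO_Y,\OO_X)$, and put $\mc L_s^*=\HOM(\mc L_s,\OO_X)=f_*\mc C(s)$. These duals are not derived. Evaluation gives a natural map
\[ \Hh^q(X,M\otimes\mc L_s^*)\longrightarrow\Hom(\mc L_s[-q],M). \]
A map $\mc L_s^r[-q]\to M$ whose components lie in its image is called a \emph{trace map}. Although $\mc L_s$ is not locally free, such maps can be lifted, in the following sense.

\begin{lemma}\label{lifting}
Let $E$ be a complex and $\Phi$ a cohomological functor with a natural transformation $\Phi\to\Hom(E,-)$. Suppose that $M$ is built from $M_1,\dots,M_g$, that $\Phi(M_i[1])=0$ for all $i$, and that $\alpha_i\colon E^{r_i}\to M_i$ are maps whose components come from $\Phi$. Then there is a map $E^{r_1+\dots+r_g}\to M$ with components coming from $\Phi$ whose cone is built from the cones of the $\alpha_i$.
\end{lemma}
\begin{proof}
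By induction it suffices to treat a triangle $M_1\to M\to M_2$. The map $\Phi(M)\to\Phi(M_2)$ is surjective, so $\alpha_2$ lifts to $M$. Combine the lift with $\alpha_1$ and apply the octahedral axiom.
\end{proof}

We call a complex \emph{negligible} if it lies in $\DD^{\le-d-1}$. On $X$ and on $Y$, the tensor product of a negligible complex with a sheaf has no hypercohomology in non-negative degrees.

\begin{prop}\label{linear}
Let $\mf M$ be a bounded family with members in $\DD^{\le0}$. There are positive integers $\lambda$, $\rho$ such that for all $u\ge1$, $M\in\mf M_u$ and $s\ge\lambda u$:
\begin{enumerate}
\item $\Hh^i(X,M\otimes\mc L_s^*)=0$ for $i>0$;
\item there is a trace map $\mc L_s^\rho\to M$ which is onto in degree $0$.
\end{enumerate}
\end{prop}
\begin{proof}
Call a family on $Y$ \emph{$q$-cellular} if, for some $C$, each of its members of index $u$ is built from negligible complexes and at most $C$ \emph{cells} $\OO_Y(m)[-j]$ with $j\le q$ and $|m|\le Cu$. We shall show that $f^*\mf M$ is $0$-cellular.

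\emph{Step 1: $f^*\mf M$ is $q$-cellular for some $q$.} Let $p\colon Y\times\PP^N\to Y$ be the projection. For a kernel $\mc K$, base change gives $f^*(\mc K\tw m)=p_*(\mc K'(0,m))$, where $\mc K'$ is the pullback of $\mc K$. The support $Z$ of $\mc K'$ is finite over $Y$, and $\mc K'$ is built from a negligible complex and finitely many shifts of coherent sheaves $\mc F$ on $Z$.

Since $\OO_Z(1,0)$ is ample, there is $c$ such that both $\OO_Z(c,\pm1)$ are globally generated. Use (K) for one of them, with $k=|b|$. It shows that $\mc F(a,b)$ is built from a fixed number of copies of $\mc F(a-c|b|,0)$ and of complexes $\mc F(a',b')[i]$ with $i\ge1$, where $|a'|+|b'|$ is at most a fixed multiple of $|a|+|b|$. Repeat this for the latter complexes until they are negligible, which takes a fixed number of rounds. Finally, $p_*(\mc F(a,0))=(p_*\mc F)(a)$, and we use a fixed resolution of $p_*\mc F$ by sums of sheaves $\OO_Y(m)$.

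\emph{Step 2: if a family is $q$-cellular and $q\ge0$, there is $c$ such that each member $M$ of index $u$ receives a map from $\OO_Y(-cu)^r[-q]$, with $r$ bounded, and the cones form a $(q-1)$-cellular family.} By Serre's vanishing theorem, we can choose $c\ge C$ such that $\OO_Y(m+cu)$ has no higher cohomology whenever $|m|\le Cu$. Cover each cell $\OO_Y(m)[-q]$ by $\OO_Y(-cu)^{N+1}[-q]$, using the $(m+cu)$-th powers of the coordinates, and cover the other constituents by zero. The assertion follows from (K) and Lemma~\ref{lifting}, with $E=\OO_Y(-cu)[-q]$ and $\Phi=\Hom(E,-)$.

\emph{Step 3: for $q\ge1$, a $q$-cellular family with members in $\DD^{\le q-1}$ is $(q-1)$-cellular.} Applying Step 2 twice gives triangles
\[ \mc V[-q]\to M\to M',\qquad\mc V'[1-q]\to M'\to M'', \]
where the $M''$ form a $(q-2)$-cellular family. The composite $\mc V'\to\mc H^{q-1}(M')\to\mc V$ is surjective because $\mc H^{q-1}(M'')=\mc H^q(M)=0$. If $\mc N$ is its kernel, the octahedral axiom gives a triangle $\mc N[1-q]\to M\to M''$. The Buchsbaum--Rim complex \cite[A2.6]{Ei} is a finite left resolution of $\mc N$ with terms
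\[ \textstyle\bigwedge^{\operatorname{rank}\mc V+1+i}\mc V'\otimes(\operatorname{Sym}^i\mc V)^\vee\otimes\det\mc V^\vee,\qquad i\ge0. \]
These are sums of boundedly many sheaves $\OO_Y(m)$ with $|m|/u$ bounded, as required.

Thus $f^*\mf M$ is $0$-cellular. Since $M\otimes\mc L_s^*=f_*(f^*M\otimes\mc C(s))$, assertion (1) follows from Serre's vanishing theorem for $\mc C$.

For (2), Step 2 gives a map $\OO_Y(-cu)^r\to f^*M$ onto in degree $0$. For large $k$, the sheaf $\mc C(k)$ is generated by a number of sections independent of $k$: multiply generators of one twist by powers of the coordinates. So for $\lambda$ large, a fixed number $\rho$ of classes in $\Hh^0(Y,f^*M\otimes\mc C(s))$ generate $\mc H^0(f^*M\otimes\mc C(s))$. In degree $0$, the associated trace map is the composite
\[ \mc L_s^\rho\twoheadrightarrow f_*\mc H^0(f^*M\otimes\mc C)=\mc H^0(M\otimes f_*\mc C)\longrightarrow\mc H^0(M). \]
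The last arrow is induced by evaluation at $1$, which is a surjection $f_*\mc C\to\OO_X$ by the local splitting.
\end{proof}

\section{Reduction of the amplitude}\label{sec-amplitude}

Choose $n_0$ such that $X$, $f$ and $Y\subseteq\PP^N$ are defined over $A_{n_0}$. Let $\Sigma$ be the set of all $n_0$-constant points of $X$, and take $\mc G$ as in Proposition~\ref{two-term}. Put
\[ \mc W=\mc G^\vee(-N-1)[N],\qquad\mc U=\tau^{\le1}\mc W,\qquad\mc T=\tau^{\ge2}\mc W, \]
and fix $b\ge1$ with $\mc W\in\DD^{\le b}$. By~\eqref{duality}, $\mc W\tw m=\mc G\tw{-m}^\vee$. Hence there is a closed subscheme $Z\subseteq X$, disjoint from $\Sigma$, such that the cohomology sheaves of $\mc T$ are sheaves on $Z\times\PP^N$.

Let $Z$ be defined over $A_{n_0+r}$, with $r\ge1$, and divide the variables after $t_{n_0}$ into consecutive blocks of length $r$. Exchanging the first block with the $i$-th defines an automorphism of $A$ over $A_{n_0}$. It induces automorphisms of the schemes $X$, $Y$ and $\PP^N$, compatible with $f$ and $\OO(1)$ and preserving $\Sigma$. We denote the resulting conjugates of subschemes and complexes by a superscript $(i)$.

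\begin{lemma}\label{position}
Each point of $X$ lies in at most $d$ of the subschemes $Z^{(i)}$.
\end{lemma}
\begin{proof}
Work in a fibre over $\Spec A$. Let $i_1<\dots<i_j<i$, with $j\ge0$, and let $\eta$ be a generic point of $Z^{(i_1)}\cap\dots\cap Z^{(i_j)}$ in this fibre. The variables of the $i$-th block are algebraically independent over the residue field of the image of $\eta$ in the model of $X$ over $A_{n_0}$. So in the model obtained by adjoining only the $i$-th block, $\eta$ has the same image as a point of $\Sigma$. Since $Z^{(i)}$ is defined in that model and misses $\Sigma$, it does not contain $\eta$. Inductively, a $j$-fold intersection has dimension at most $d-j$ in each fibre.
\end{proof}

In the next lemma it is essential that $\lambda_0$ depends on neither $\ell$ nor $h$, and that $g(\ell)$ does not depend on $h$.

\begin{lemma}\label{few}
There are an integer $\lambda_0$ and integers $g(\ell)$, $\ell\ge1$, with the following property. For all $\ell,h\ge1$ and all sufficiently large $u$, the complex $\bigoplus_{i=1}^h\mc T^{(i)}\tw{\ell u}$ is built from negligible complexes and at most $g(\ell)$ complexes
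\begin{equation}\label{cells}
\mc L_m[-j],\qquad 0\le m\le\lambda_0u,\quad-d\le j\le b.
\end{equation}
\end{lemma}
\begin{proof}
Apply (K) repeatedly to the $u$-th powers of the coordinates of $\PP^N$. This builds $\mc T\tw{\ell u}$ from complexes $\mc F[-j]$, where $j\le b$ and $\mc F$ is one of the sheaves $\mc H^q(\mc T)\tw{-ku}$ with $0\le k\le N$. The number of these complexes depends only on $\ell$.

The sheaves $\mc F$ form a bounded family on $Z$ which is independent of $\ell$. Apply Proposition~\ref{linear}(2) on $Z$ to this family, then to the kernels of the resulting surjections, and so on, $b+d+1$ times in all. With $Y_Z=Y\times_XZ$, we find that $\mc T\tw{\ell u}$ is built from negligible complexes and complexes
\[ f_*\OO_{Y_Z}(-cu)[-j],\qquad0\le c\le c_0,\quad -d\le j\le b. \]
Here $c_0$ is independent of $\ell$, and the number of these complexes is bounded in terms of $\ell$. Now take the direct sum of the first $h$ conjugates of this description. The effect is to replace $\OO_{Y_Z}$ by $\mc S=\bigoplus_{i=1}^h\OO_{Y_Z}^{(i)}$.

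By Lemma~\ref{position}, for each $k$ the dimension of $\Tor_k^{\OO_Y}(\mc S,\kappa(y))$ is bounded independently of $h$ and of $y\in Y$. Lemma~\ref{generic}(2) gives a surjection $\OO_Y(-e_0)^{r_0}\to\mc S$ with $e_0\ge0$ and $r_0$ independent of $h$. The $\Tor$ spaces of its kernel again have bounded dimensions. Continuing, we get a resolution of $\mc S$ with terms $\OO_Y(-e_k)^{r_k}$, where only the $e_k\ge0$ depend on $h$. The part beyond $k=b+d$ contributes negligible complexes. The lemma follows with $\lambda_0=c_0+1$, for $u\ge\max(e_0,\dots,e_{b+d})$.
\end{proof}

\begin{lemma}\label{degree-one}
There is $r'$ such that for all large $m$ some map $\OO_X^{r'}[-1]\to\mc U\tw m$ is onto in degree $1$.
\end{lemma}
\begin{proof}
It suffices to find such a map for one $m$, since we can then multiply by powers of the coordinates. The sheaf $\mc F=\mc H^1(\mc U)$ lives on an admissible subscheme $D$ containing the support of $\mc U$, and $\OO_D(1)$ is ample. By Serre's vanishing theorem, $\Hh^1(X,\mc U\tw m)\to\Hh^0(X,\mc F\tw m)$ is surjective for large $m$. It remains to see that $\mc F\tw m$ is globally generated for arbitrarily large $m$.

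As $\mc F$ is a quotient of a sum of copies of one twist of $\OO_D$, we may assume $\mc F=\OO_D$. Embed $D$ in a projective space by $\OO_D(m_1)$. The fibre of $D$ over $x\in X$ becomes a finite subscheme of that projective space over $\kappa(x)$, of degree at most some fixed $\mu$. Forms of any degree $j\ge\mu$ restrict surjectively to such a subscheme. Hence $\OO_D\tw{jm_1}$ is globally generated.
\end{proof}

For $a\ge0$, consider the following statement.
\begin{itemize}
\item[$(\mathrm R_a)$] There is a perfectly bounded family $(E_u)_{u\ge1}$ of complexes of amplitude $[-a,0]$, with maps $E_u\to\mc L_u$ which are onto in degree $0$.
\end{itemize}

\begin{prop}\label{shorten}
If $1\le a\le b$, then $(\mathrm R_a)$ implies $(\mathrm R_{a-1})$.
\end{prop}
\begin{proof}
Let $(E_u)$ be as in $(\mathrm R_a)$.

\emph{Step 1: the constants.} We define bounded families $\mf M^q$ with members in $\DD^{\le q}$ by descending induction. Let $\mf M^b_u$ consist of the complexes~\eqref{cells}. Given $\mf M^q$ with $q\ge a$, let $\lambda_q$, $\rho_q$ be the integers provided by Proposition~\ref{linear} for $\mf M^q[q]$, and put
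\[ F_q=E_{\lambda_qu}[-q],\qquad\Phi_q(M)=\Hh^q(X,M\otimes\mc L^*_{\lambda_qu}). \]
Composing trace maps with $E_{\lambda_qu}\to\mc L_{\lambda_qu}$ gives a natural transformation $\Phi_q\to\Hom(F_q,-)$. Let $\mf M^{q-1}_u$ consist of the cones of all maps $F_q^{\rho_q}\to M$ which are onto in degree $q$, where $M\in\mf M_u^q$.

The complexes $F_a^\vee$ lie in $\DD^{\le0}$ and form a bounded family. Proposition~\ref{linear} gives $\ell$, $\rho$ and, for every $u$, a map
\begin{equation}\label{dual-cover}
\mc L_{\ell u}^\rho\longrightarrow F_a^\vee
\end{equation}
onto in degree $0$. Put $g=g(\ell)$ and $h=\rho\rho_ag+1$. None of these numbers depends on $u$, which we now take sufficiently large. Denote by $U\to W\to T$ the direct sum, over $1\le i\le h$, of the triangles
\[ \mc U^{(i)}\tw{\ell u}\to\mc W^{(i)}\tw{\ell u}\to\mc T^{(i)}\tw{\ell u}. \]

\emph{Step 2: the upper end.} Put $T_b=T$. By Lemma~\ref{few}, it is built from negligible complexes and at most $g$ members of $\mf M_u^b$. Apply Proposition~\ref{linear} and Lemma~\ref{lifting} successively for $q=b,\dots,a$, covering negligible complexes by zero. We get maps $F_q^{r_q}\to T_q$ coming from $\Phi_q$, with $r_q\le\rho_qg$, whose cones $T_{q-1}$ are built from negligible complexes and at most $g$ members of $\mf M_u^{q-1}$. In particular, $T_{q-1}\in\DD^{\le q-1}$.

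The group $\Phi_q(U[1])$ is the $(q+1)$-st hypercohomology of a fixed complex in $\DD^{\le1}$ on $Y\times\PP^N$, twisted by $\OO(\lambda_q,\ell)^{\otimes u}$. As $q\ge1$, it vanishes for large $u$. Starting from $W_b=W$, we can therefore lift the above maps one after another and form their cones. This gives perfect complexes
\[ W=W_b\to W_{b-1}\to\dots\to W_a, \]
triangles $U\to W_q\to T_q$, and a last lift $\alpha\colon F\to W_a$, where $F=F_a^{r_a}$. We have $W_a\in\DD^{\le a}$.

If $a\ge2$, then $\mc H^a(W_a)=\mc H^a(T_a)$, so $\alpha$ is onto in degree $a$. If $a=1$, Lemma~\ref{degree-one} gives a map $\OO_X^{hr'}[-1]\to U$ onto in degree $1$. In this case we replace $W_1$ by the cone of the composite $\OO_X^{hr'}[-1]\to W_1$, after which $\alpha$ is again onto in degree $a$.

\emph{Step 3: the lower end.} The cone of $W\to W_a$ is built from copies of $\OO_X$ and of $F_q[1]$ with $q>a$. The latter have amplitude $[q-1-a,q-1]$, so the dual of the cone lies in $\DD^{\le0}$. Consequently $W_a^\vee\in\DD^{\le0}$, and both maps
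\[ W_a^\vee\longrightarrow W^\vee=\bigoplus_{i=1}^h\mc G^{(i)}\tw{-\ell u}\longrightarrow\mc L_{\ell u}^h \]
are onto in degree $0$. Since $h\ge\rho r_a+1$, we can use~\eqref{dual-cover} to obtain a map
\[ (\beta^\vee,\gamma)\colon W_a^\vee\longrightarrow F^\vee\oplus\mc L_{\ell u} \]
onto in degree $0$. Here $\beta\colon F\to W_a$ denotes the dual of the first component.

\emph{Step 4: both ends at once.} Consider the pencil $y\alpha+z\beta$ on $X\times\PP^1$. Surjectivity on the top cohomology is an open condition and $X$ is proper. So the points of $\PP^1$ over which $y\alpha+z\beta$ is not onto in degree $a$ form a closed set, and this set misses the section $(1:0)$. Likewise, the points over which $(y\alpha^\vee+z\beta^\vee,\gamma)$ is not onto in degree $0$ form a closed set missing $(0:1)$. Both sets are defined over some $A_n$ and contain no fibre over $\Spec A_n$. They are therefore disjoint from the section $(1:t_{n+1})$.

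Put $\varphi=\alpha+t_{n+1}\beta$ and $E'_u=\cone(\varphi)^\vee$. As $\varphi$ is onto in degree $a$, its cone lies in $\DD^{\le a-1}$. As $\varphi^\vee$ is onto in degree $0$, the triangle
\[ E'_u\longrightarrow W_a^\vee\xrightarrow{\ \varphi^\vee\ }F^\vee \]
shows that $E'_u\in\DD^{\le0}$. Thus $E'_u$ has amplitude $[1-a,0]$. Moreover, $\mc H^0(E'_u)$ surjects onto the kernel of $\mc H^0(\varphi^\vee)$, and $\gamma$ maps this kernel onto $\mc L_{\ell u}$.

The complexes $E'_u$, defined for $u\ge u_0$ say, are perfectly bounded by construction. For every $s\ge u$, powers of the coordinates give a surjection $\mc L_s^{N+1}\to\mc L_u$. Hence the family $(E'_{\max(u,u_0)})^{N+1}$ proves $(\mathrm R_{a-1})$.
\end{proof}

\begin{thm}\label{proper}
A proper $A$-scheme which has a finite surjective cover by a projective $A$-scheme has the resolution property.
\end{thm}
\begin{proof}
The complexes $\mc G\tw{-u}$ prove $(\mathrm R_b)$, so $(\mathrm R_0)$ holds by Proposition~\ref{shorten}. Every $\mc L_u$ is thus a quotient of a vector bundle. By Proposition~\ref{linear}(2), every coherent sheaf is a quotient of some $\mc L_u^\rho$.
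\end{proof}

\section{Existence of locally free generators}\label{sec-generators}

To remove the base ring $A$ we use Skolem's theorem \cite{Sk}: a primitive polynomial in $\ZZ[t_1,\dots,t_n]$ takes a unit value at some point whose coordinates are algebraic integers. To remove properness we use two consequences of the flattening theorem \cite[I, 5.7.10 and 5.7.12]{RG}. Let $V'\to V$ be a proper morphism of Noetherian schemes and $V_0\subseteq V$ an open set. If the morphism is finite over $V_0$, then its strict transform under some blow-up of $V$ with centre outside $V_0$ is finite. If it is an isomorphism over $V_0$, then some such blow-up factors through it.

\begin{thm}\label{main}
Let $X$ be a quasicompact quasiseparated scheme and $Y\to X$ an integral surjective morphism. If $Y$ has an ample invertible sheaf, then $\QCoh(X)$ is generated by vector bundles.
\end{thm}
\begin{proof}
Suppose first that $X$ is proper over $\ZZ$ and $Y\to X$ is finite. Let $\mc F$ be a coherent sheaf on $X$. By Theorem~\ref{proper}, its pullback to $X\otimes A$ is a quotient of a vector bundle. This surjection is defined over $\ZZ[t_1,\dots,t_n][1/g]$ for some primitive polynomial $g$. By Skolem's theorem, that ring maps to the ring of integers $R$ of a number field. So $\mc F\otimes R$ is a quotient of a vector bundle on $X\otimes R$. The direct image of this bundle is a vector bundle on $X$ which surjects onto $\mc F^{\operatorname{rank}R}$, and hence onto $\mc F$.

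Next, let $X$ be of finite type over $\ZZ$ and $Y\to X$ finite. Then $Y$ is quasiprojective, and $X$ is separated, being the image of $Y$ under a finite surjection. By Nagata's theorem, $X$ is dense and open in a proper scheme $X^+$. Let $Y^+$ be a projective scheme containing $Y$ as a dense open set. After blowing up $Y^+$ outside $Y$ so as to dominate the closure of the graph, we may assume that $Y\to X$ extends to $Y^+\to X^+$. The preimage of $X$ is $Y$, since $Y$ is dense and proper over $X$.

Now choose a blow-up $\bar X$ of $X^+$ outside $X$ over which the strict transform $\bar Y$ of $Y^+$ is finite. The scheme $\bar Y$ is a blow-up of $Y^+$, so it is projective. It surjects onto $\bar X$ because $X$ is dense. The first case applies to $\bar X$, and every coherent sheaf on $X$ extends to $\bar X$.

In general, $Y$ is a limit of finite and finitely presented $X$-schemes \cite[09YZ]{Stacks}. All of them surject onto $X$, and one of them has an ample invertible sheaf \cite[09MT]{Stacks}, so we may replace $Y$ by it. Write $X$ as a limit of schemes of finite type over $\ZZ$ with affine transition maps \cite[C.9]{TT}. The finite surjection and the ample sheaf descend to one of these schemes $X_0$, by \cite[IV, 8.8.2 and 8.10.5]{EGA} and \cite[09MT]{Stacks}. Thus vector bundles generate $\QCoh(X_0)$. The projection $p\colon X\to X_0$ is affine, so every quasicoherent sheaf $\mc M$ on $X$ is a quotient of $p^*p_*\mc M$. It follows that the pullbacks of these bundles generate $\QCoh(X)$.
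\end{proof}

\begin{cor}\label{classes}
A scheme $X$ has the resolution property in each of the following cases:
\begin{enumerate}
\item $X$ is Noetherian and the normalization of $X_{\mathrm{red}}$ has an ample invertible sheaf; this holds, for instance, if each irreducible component has one;
\item $X$ is of finite type over a field and every finite subset of $X$ lies in an open affine set.
\end{enumerate}
\end{cor}
\begin{proof}
Normalization is integral and surjective, which gives (1). In case (2), $X$ is separated. Let $Y$ be the normalization of the reduced base change of $X$ to the algebraic closure of the field. It is integral over $X$, so it inherits the condition on finite subsets. By Benoist's theorem \cite[Corollary 2]{Be}, a normal variety satisfying this condition is quasiprojective, and Theorem~\ref{main} applies.
\end{proof}

\begin{cor}
Let $X$ be as in Theorem~\ref{main}. Then $X$ is the quotient of a quasiaffine scheme by a free action of some $\mathrm{GL}_n$, and every perfect complex on $X$ is represented by a bounded complex of vector bundles. If $X$ is connected, proper over a field and of positive dimension, then it carries a non-trivial vector bundle.
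\end{cor}
\begin{proof}
The first two assertions hold for all quasicompact quasiseparated schemes with the resolution property, by \cite[Theorem 1.1]{Gr2} and \cite[0F8F]{Stacks}. If all vector bundles are trivial, then $\OO_X$ is a generator, so $X$ is quasiaffine \cite[II, 5.1.2]{EGA}. A proper quasiaffine scheme over a field is finite.
\end{proof}

\begin{exmpl}\label{ex-veronese}
Let $r\ge1$. In a projective space $\PP^n$ of large dimension over a field, choose two disjoint copies of $\PP^r$, one embedded linearly and the other by quadrics. Identifying them produces a proper variety $X$ with normalization $\PP^n$ \cite[Th\'eor\`eme 5.4]{Fe}.

Suppose that the pullback to $\PP^n$ of a vector bundle on $X$ has $i$-th Chern class $mH^i$, where $H$ is the hyperplane class and $1\le i\le r$. Restriction to the two copies of $\PP^r$ gives $m=2^im$, so $m=0$. In particular, every invertible sheaf on $X$ becomes trivial on $\PP^n$, and $X$ has no ample family. By Corollary~\ref{classes}, vector bundles nevertheless generate $\QCoh(X)$, although the first $r$ Chern classes of each of them vanish on $\PP^n$.
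\end{exmpl}

\begin{remark}
Integral covers cannot be replaced by \'etale ones in Theorem~\ref{main}: the plane with doubled origin is covered by two affine planes, yet it does not even have a flat generator \cite{SS}. Note also that a normal variety satisfies the hypothesis of the theorem only if it is quasiprojective. The theorem shows that passing from a quasiprojective normalization to an arbitrary non-normal, reducible or non-reduced scheme preserves the resolution property; it does not address Totaro's question for normal varieties which are not quasiprojective.
\end{remark}

\end{document}
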